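\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\title{The Brauer group of a simple field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Fact}[Theorem]{Fact}
\newtheorem{Corollary}[Theorem]{Corollary}
\newcommand{\Br}{\mathrm{Br}}
\newcommand{\acl}{\mathrm{acl}}
\newcommand{\tp}{\mathrm{tp}}
\newcommand{\St}{\mathrm{St}}
\newcommand{\Stab}{\mathrm{Stab}}
\newenvironment{proof}{\noindent{\em Proof.}}{\hfill$\Box$\par\medskip}

\begin{document}
\maketitle

\begin{abstract}
We show that every field of positive characteristic with simple theory has
trivial Brauer group, and deduce that every division ring of positive
characteristic with simple theory is commutative. In characteristic $0$ the
Brauer group of a simple field is trivial if all types have finite weight.
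Without this assumption its $2$-torsion is finite, and is trivial if the
theory is stable. The same holds for the $\ell$-torsion in the presence of the
roots of unity of $\ell$-power order.
\end{abstract}

\section{Introduction}
The theory of forking in simple theories is due to Kim \cite{Kim} and Kim and
Pillay \cite{KP}, and that of generic types of groups in such theories to Pillay
\cite{Pillay}. With these tools Pillay, Scanlon and Wagner \cite{PSW} proved that
supersimple fields have trivial Brauer group and that supersimple division rings
are commutative. Their results on generic types need only simplicity. The
$SU$-rank enters their treatment of the Brauer group through two of its
consequences: the field is perfect, and the nonzero $n$th powers form a
subgroup of finite index.

Every infinite simple field (that is, field with simple theory) is
conjectured to be bounded and pseudo-algebraically closed, so supersimplicity
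ought to be superfluous. Several results point this way. Simple fields have
only finitely many Artin--Schreier extensions \cite{KSW}, and simple division
rings of positive characteristic are finite-dimensional over their centres
\cite{Milliet}. Pillay and Walsberg \cite{PW} showed that {\em large} simple
fields are bounded, and have trivial Brauer group if they are perfect; see also
\cite{KMW}. For {\em stable} theories, Conant, Freitag, Terry and Ye \cite{CFTY}
recently proved that infinite fields of positive characteristic are separably
closed, and Johnson and Ye \cite{JY} that infinite fields are algebraically
closed if all types have finite weight.

In positive characteristic we remove supersimplicity altogether. Every simple
field of positive characteristic has trivial Brauer group, with no
assumption of perfectness, boundedness or largeness (Theorem \ref{main}), and
every simple division ring of positive characteristic is commutative (Theorem
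\ref{division}). In characteristic $0$ the Brauer group is trivial
whenever the theory has finite weight, which includes the supersimple
case (Theorem \ref{main} again). For an arbitrary simple field $K$ of
characteristic $0$ we prove that the $\ell$-torsion of the Brauer group is finite,
and trivial in the stable case, provided that $\ell=2$ or that $K(\mu_\ell)$
contains all roots of unity of $\ell$-power order (Theorem \ref{zero}). In
particular every conic over a stable field has a rational point.

This falls short of the statement one would like, namely that {\em all} simple
fields have trivial Brauer group. The difficulties remaining in characteristic
$0$ are described at the end of section 5. We do not settle the conjecture of
\cite{PSW} that supersimple fields are pseudo-algebraically closed.

Section 2 contains the model-theoretic preliminaries. In section 3 we show that
the $\ell$th powers have finite index, for $\ell$ prime to the characteristic,
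under either hypothesis of Theorem \ref{main}. That theorem is proved in section
4. Section 5, on characteristic $0$, works directly with norm groups, and
section 6 concerns division rings.

Two ideas in section 3 are borrowed. The use of powers of Frobenius, which
preserve the power classes of differences, comes from \cite{CFTY}. There it
produces the order property from the finite subfields of a stable field. A
simple field may have few finite subfields and may have the order property,
so we prove instead that these powers of Frobenius have uniformly definable
inverses. The use of a finite-to-one map $X\times Y\to Y$ to produce infinite
weight comes from \cite{JY}. In section 5, Lemma \ref{affine} is in the spirit of
\cite{Ziegler}, and Proposition \ref{forms} imitates the repeated
Cauchy--Schwarz arguments of additive combinatorics \cite{Gowers}.

\section{Generic types and local ranks}
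We work in a big saturated model of a simple theory $T$, with imaginaries
included. By $M$ we mean a small model, and by $K$ an infinite definable
field. Parameters will be named freely, so that $K$, for instance, is
$\emptyset$-definable. Finite extensions of $K$ are again definable. Being a
matrix algebra is a first-order property, so $\Br(K(M))$ embeds in $\Br(K)$, and
our theorems hold in all models.

The set of $n$th powers in a field or multiplicative group $X$ is written
$X^{[n]}$, and we put $P_n=(K^*)^{[n]}$. For a definable subgroup $U$ of $K^*$,
let $\chi_U:K^*\to K^*/U$ be the quotient map. We write $K^*/U$ additively, and
let $\chi_U(0)$ be a new symbol $\infty$.

The following can be found in \cite{Pillay}, \cite[Chapter 4]{Wagner} and
\cite[sections 2 and 3]{PSW}.

\begin{Fact}\label{generics}
(i) The additive and multiplicative generics of $K$ coincide. Thus genericity
over $A$ is preserved by fractional linear transformations defined over $A$. The
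generics of $K^n$ are the tuples of independent generics of $K$, and they are
preserved by invertible linear maps defined over $A$.

\noindent
(ii) Surjective definable homomorphisms send generics to generics. A
type-definable subgroup of $G$ has bounded index if and only if it contains a
generic of $G$ (over its parameters), and then its generics are generics of $G$.
For definable subgroups, bounded index means finite index. In particular, if
$U\leq G$ is $A$-definable and $gU\in\acl(A)$ for some $g$ generic over $A$, then
$U$ has finite index.

\noindent
(iii) If $U\leq K^*$ is definable of finite index, then $1\in aU+bU$ for all
$a,b\in K^*$.

\noindent
(iv) Let $p$ be a type over $M$ in a definable abelian group. Let $\St(p)$ be
the set of $d$ such that $d=g'-g$ for some realizations $g,g'$ of $p$, each
independent from $d$ over $M$. The group $\Stab(p)$ generated by $\St(p)$ is
type-definable over $M$, and all its generics over $M$ lie in $\St(p)$.
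\end{Fact}

Let a definable group $G$ act definably on a set $X$. We need only two cases:
$G$ acting on itself by translation, and the affine group acting on $K$. For a
formula $\varphi(x,y)$ and $k\geq2$, let $D_{\varphi,k}(\pi)$ be the local rank
$D(\pi,\varphi(z\cdot x,y),k)$ of a partial type $\pi$ in $X$, where $z$ ranges
over $G$. We write $D(g/B)$ for $D(\tp(g/B))$. A statement about $D$ without
subscripts is meant for all $\varphi$ and $k$. From the same sources and
\cite{KP} we have:

\begin{Fact}\label{ranks}
(i) The ranks $D$ are finite, monotone and $G$-invariant.

\noindent
(ii) $g$ is independent from $B$ over $A$ if and only if $D(g/A\cup B)=D(g/A)$.

\noindent
(iii) Let $U\subseteq X$ be a $B$-definable group whose translations are induced
by elements of $G$. If $g$ is generic in $U$ over $B$, then $D(g/B)=D(U)$.

\noindent
(iv) $D_{\varphi,k}(g/b)\geq n$ is a closed condition on $\tp(g,b)$.
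\end{Fact}

\begin{Lemma}\label{chain}
Let $G_0\geq G_1\geq\cdots$ be definable subgroups of a definable group $G$. There
is no uniformly definable family of partial functions $f_j$ on $G$ such that each
$f_j$ is defined on $G_j$, is constant on each coset of $G_{j+1}$ in $G_j$, and takes
infinitely many values on $G_j$.
\end{Lemma}
\begin{proof}
The fibres of all the $f_j$ would be instances of one formula $\varphi$. For
each $j$, infinitely many pairwise disjoint instances meet $G_j$ in a set
containing a translate of $G_{j+1}$. Hence
$D_{\varphi,2}(G_j)>D_{\varphi,2}(G_{j+1})$ for all $j$, which is impossible.
\end{proof}

\begin{Lemma}\label{kim}
Let $\theta(x,y)$ be a formula, with $y$ ranging over $K$, such that $\theta(c,b)$
fails whenever $b$ is generic over $c$. Then there are generics
$b_1,\dots,b_N$ of $K$ such that $\bigwedge_{i\leq N}\theta(x,b_i)$ is inconsistent.
\end{Lemma}
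\begin{proof}
Take a Morley sequence $b_1,b_2,\dots$ in a generic type. If
$\{\theta(x,b_i):i\geq1\}$ were consistent, then by Kim's lemma \cite{Kim}
$\theta(x,b_1)$ would not fork over $\emptyset$. It would have a solution $c$
independent from $b_1$, and $b_1$ would be generic over $c$. Now use compactness.
\end{proof}

\section{Power classes in simple fields}
If a subgroup of $K^*$ has infinite index, then finitely many classes modulo
that subgroup serve as coordinates on the whole field.

\begin{Lemma}\label{separate}
Let $U\leq K^*$ be definable of infinite index. There are $b_1,\dots,b_N\in K$
such that the map
\[ x\mapsto(\chi_U(x-b_1),\dots,\chi_U(x-b_N)) \]
is injective on $K$.
\end{Lemma}
\begin{proof}
If $x\neq x'$ and $b$ is generic over $x,x'$, then $(x-b)/(x'-b)$ is generic, and
so is not in $U$. Apply Lemma \ref{kim} to the formula
``$x\neq x'$ and $\chi_U(x-y)=\chi_U(x'-y)$''.
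\end{proof}

\begin{Proposition}\label{charp}
Suppose that $K$ has characteristic $p>0$, and let $\ell\neq p$ be a prime. Then
$K^*/P_\ell$ is finite.
\end{Proposition}
\begin{proof}
Suppose not. Let $\chi=\chi_{P_\ell}$, and take $b_1,\dots,b_N$ as in Lemma
\ref{separate}. Put $q=p^{\ell-1}$. Any power $m$ of $q$ is congruent to $1$ modulo
$\ell$, so
\[ \chi(x^m-y^m)=\chi((x-y)^m)=\chi(x-y)\qquad(x,y\in K). \]
Define $g_m(w)=x$ to mean that
\[ \chi(x-b_i)=\chi(w-b_i^m)\qquad(i=1,\dots,N). \]
By the choice of the $b_i$ this is a partial function. It depends on $m$ only
through the parameters $b_1^m,\dots,b_N^m$, so the $g_m$ are uniformly definable.
Moreover $g_m(x^m)=x$ for all $x\in K$.

\medskip\noindent
{\bf Case I. $K$ is imperfect.} The additive group $K/K^{[q]}$ is infinite, being a
nonzero vector space over $K^{[q]}$. Let $G_j$ be the additive group $K^{[q^j]}$,
and let $f_j(w)=g_{q^j}(w)+K^{[q]}$. With $m=q^j$ we have
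$f_j(x^m+z^{qm})=x+K^{[q]}$ for all $x,z\in K$. So $f_j$ is constant on the cosets
of $G_{j+1}$ in $G_j$ and takes infinitely many values on $G_j$. This contradicts
Lemma \ref{chain}.

\medskip\noindent
{\bf Case II. $K$ is perfect.} Now $g_m$ is exactly the inverse of $x\mapsto x^m$,
and so the groups
\[ P_{m-1}=\{w/g_m(w):w\in K^*\} \]
are uniformly definable. For any $n\geq1$ we have $P_{n\ell}\neq P_n$, since
otherwise $K^*=\mu_n(K)P_\ell$ and $P_\ell$ would have finite index. Put
$m_j=q^{\ell^j}$. Then
\[ m_{j+1}-1=(m_j-1)(1+m_j+\dots+m_j^{\ell-1}), \]
and the last factor is divisible by $\ell$. Hence the groups $P_{m_j-1}$ form a
strictly decreasing chain. This gives the strict order property, contradicting
simplicity.
\end{proof}

Say that $T$ has {\em finite weight} if no finite tuple forks over a set $A$ with
every term of an infinite $A$-independent sequence. These are the simple
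theories which are strong in the sense of \cite{Adler}. Supersimple theories have
finite weight, as such a configuration gives an infinite forking chain.

\begin{Proposition}\label{weight}
If $T$ has finite weight, then $K^*/P_\ell$ is finite for every prime $\ell$.
\end{Proposition}
\begin{proof}
Suppose not, take $b_1,\dots,b_N$ as in Lemma \ref{separate} for $U=P_\ell$, and
name them. Let $X=K\setminus\{b_1,\dots,b_N\}$ and $Y=(K^*)^N$. Define
$F:X\times Y\to Y$ by
\[ F(x,y_1,\dots,y_N)=((x-b_1)y_1^\ell,\dots,(x-b_N)y_N^\ell). \]
The power classes of the coordinates determine $x$, and then the $y_i^\ell$ are
determined. So $F$ is finite-to-one. Let $x_0,x_1,\dots$ be independent generics.
By compactness there are $z_0,z_1,\ldots\in Y$ with $z_j=F(x_j,z_{j+1})$ for all
$j$. Then every $x_j$ lies in $\acl(z_0)$, so $z_0$ forks with every $x_j$.
\end{proof}

\section{Triviality of the Brauer group}
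We recall the symbols attached to cyclic extensions of prime degree; see
\cite[Chapter XIV]{Serre}.

\begin{Fact}\label{symbols}
(i) Suppose that $\ell$ is a prime different from the characteristic and that
$\mu_\ell\subseteq K$. There is a bimultiplicative antisymmetric map
$(\ ,\ ):K^*\times K^*\to\Br(K)[\ell]$ with $(x,1-x)=0$ for $x\neq0,1$. If
$L=K(a^{1/\ell})$, then $(a,b)=0$ if and only if $b$ is a norm from $L$, and every
class split by $L$ has the form $(a,b)$.

\noindent
(ii) Suppose that $K$ has characteristic $p$, and let $\wp(x)=x^p-x$. There is a
map $[\ ,\ ):K\times K^*\to\Br(K)[p]$, additive in the first variable and
multiplicative in the second, with $[\wp(x),b)=0$ and $[b,b)=0$. Every class split
by $K(\wp^{-1}(a))$ has the form $[a,b)$.
\end{Fact}

The next lemma is pure algebra and may well be known. It allows us to dispense
with perfectness.

\begin{Lemma}\label{ppart}
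If $K$ has characteristic $p$ and $K/\wp(K)$ is finite, then $[a,b)=0$ for all
$a,b$.
\end{Lemma}
\begin{proof}
Fix $b$, and let $A$ be the additive group $\{a:[a,b)=0\}$. It contains $\wp(K)$.
It also contains $b^iK^{[p]}$ for $0<i<p$, because
$0=[b^ic^p,b^ic^p)=i[b^ic^p,b)$ for $c\neq0$. Suppose that $A\neq K$, and choose a
nonzero additive map $\psi:K\to\mathbb F_p$ vanishing on $A$.

For $c\in K$ with $b+c^p\neq0$, put $\lambda=b/(b+c^p)$. Expanding the numerator
gives
\[ \lambda=\frac{b(b+c^p)^{p-1}}{(b+c^p)^p}\in\lambda^p+\sum_{0<i<p}b^iK^{[p]}. \]
So for every $x$ we have $\psi(\lambda x^p)=\psi(\lambda^px^p)=\psi(\lambda x)$.
That is, $x\mapsto\psi(\lambda x)$ vanishes on $\wp(K)$. There are infinitely many
such $\lambda$, and distinct $\lambda$ give distinct maps since $\psi\neq0$. This
contradicts the finiteness of $K/\wp(K)$.
\end{proof}

\begin{Theorem}\label{main}
Let $K$ be an infinite field definable in a simple theory $T$. If $K$ has positive
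characteristic, or if $T$ has finite weight, then $\Br(K)=0$.
\end{Theorem}
\begin{proof}
We reduce to symbols much as in \cite{PSW}. Suppose that $\alpha\in\Br(K)$ has
prime order $\ell$. Let $E$ be a finite Galois extension splitting $\alpha$, and
containing $\mu_\ell$ if $\ell$ is not the characteristic. Let $K_0$ be the fixed
field of a Sylow $\ell$-subgroup of $\mathrm{Gal}(E/K)$. Then $\alpha$ is nonzero
over $K_0$, and $\mu_\ell\subseteq K_0$ if $\ell$ is not the characteristic. There
is a tower $K_0\subset\dots\subset K_r=E$ of cyclic extensions of degree $\ell$.
Over the last $K_i$ which does not split it, $\alpha$ is a nonzero symbol. The
field $K_i$ satisfies the hypotheses of the theorem, so it is enough to show that
the symbols of Fact \ref{symbols} vanish over $K$.

If $\ell$ is the characteristic, then $K/\wp(K)$ is finite by \cite{KSW}, and
Lemma \ref{ppart} applies. Otherwise $P_\ell$ has finite index, by Proposition
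\ref{charp} or \ref{weight}. Given $a,b\in K^*$, Fact \ref{generics}(iii) provides
$x\in aP_\ell$ with $1-x\in bP_\ell$. Then $(a,b)=(x,1-x)=0$.
\end{proof}

As the theorem applies to all finite extensions, the absolute Galois group of
such a field has cohomological dimension at most $1$.

\section{Norm groups in characteristic zero}
In this section $K$ has characteristic $0$ and $\ell$ is a prime. We no longer know
that $P_\ell$ has finite index. For stable fields this would amount to the stable
fields conjecture, which is open in characteristic $0$. We show instead that norm
groups have finite index. The first step is to prove that, modulo a subgroup of
infinite index, the translates of a generic element satisfy no multiplicative
relation.

\begin{Lemma}\label{affine}
Let $V$ be an abelian group of exponent $\ell$ and $F:K\to V$ a function, both
definable over $A$. Let $u,h$ be independent generics over $A$. If
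$F(u+h)-F(u)\in\acl(Ah)$, then $F(u)\in\acl(A)$.
\end{Lemma}
\begin{proof}
Choose a model $M\supseteq A$ independent from $u,h$ over $A$. It suffices to show
that $F(u)\in M$. We work over $M$. Let $p$ be the type of $g=(u,F(u))$ in the group
$K\times V$, let $S=\Stab(p)$, and let $\pi:K\times V\to K$ be the projection.

\medskip\noindent
{\em Claim 1.} $\pi(S)$ has bounded index in $K$.

\noindent
Put $v=u+h$. Let $u'$ realize $\tp(u/Mv)$ independently from $u$ over $Mv$. Put
$h'=v-u'$, $g'=(u',F(u'))$ and $d=g'-g$. Both $F(v)-F(u)$ and $F(v)-F(u')$ lie in
$\acl(Mhh')$, and so $d$ does too. Now $u,v,u'$ are independent generics. Hence so
are $u,h,h'$, and so are $u',h,h'$. Thus $d$ is independent from each of $g$ and
$g'$, and $d\in\St(p)$. As $\pi(d)=u'-u$ is generic, the claim follows.

\medskip\noindent
{\em Claim 2.} $S\cap\ker\pi\subseteq M$.

\noindent
If $d\in\St(p)$, then $d$ is definable from $\pi(d)$ and a realization of $p$
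independent from $d$. So $d\in\acl(M\pi(d))$. Now let $c\in S\cap\ker\pi$, and let
$d$ be generic in $S$ over $Mc$. Both $d$ and $d+c$ are in $\St(p)$, and they have
the same projection. Hence $c\in\acl(Md)$. As $c$ is independent from $d$, we get
$c\in M$.

\medskip
Let $S_0=S\cap(K\times\{0\})$. It contains $\ell S$, so $\pi(S_0)$ contains
$\ell\pi(S)$. The latter has bounded index in $K$, by Claim 1 and because
multiplication by $\ell$ is an automorphism of $K$. By Claim 2, $S_0$ has bounded
index in $S$. So a generic $(e,0)$ of $S_0$ lies in $\St(p)$, and $e$ is generic in
$K$. There is therefore a realization $(u_1,F(u_1))$ of $p$, independent from $e$,
with $F(u_1+e)=F(u_1)$. As $u_1$ and $u_1+e$ are independent, $F(u_1)\in M$. Hence
$F(u)\in M$.
\end{proof}

\begin{Proposition}\label{forms}
Let $V$ be an abelian group of exponent $\ell$, let $F_1,\dots,F_r:K\to V$ be
functions, and let $L_1,\dots,L_r$ be pairwise non-proportional nonzero linear
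forms on $K^2$, all definable over $A$. Let $x$ be generic in $K^2$ over $A$. If
$\sum_iF_i(L_ix)\in\acl(A)$, then $F_i(L_ix)\in\acl(A)$ for each $i$.
\end{Proposition}
\begin{proof}
We use induction on $r$, the case $r=1$ being trivial. Let $r\geq2$. By symmetry
it is enough to treat $i=1$. Let $v$ be the vector with $L_rv=0$ and $L_1v=1$. Take
$x'$ with the same type as $x$ over $\acl(A)\cup\{L_rx\}$, and independent from $x$
over that set. Then $L_rx$, $L_1x$ and $L_1x'$ are independent generics over $A$. So
$x'=x+hv$, where $(x,h)$ is generic in $K^3$ over $A$.

The sum in the hypothesis has the same value at $x$ and at $x'$. Subtracting, we
obtain
\[ \sum_{i<r}F_i'(L_ix)=0,\qquad\mbox{where }F_i'(u)=F_i(u+hL_iv)-F_i(u). \]
The inductive hypothesis over $Ah$ gives $F_1(L_1x+h)-F_1(L_1x)\in\acl(Ah)$. Now
apply Lemma \ref{affine}.
\end{proof}

\begin{Corollary}\label{split}
Let $U\leq K^*$ be an $A$-definable subgroup of infinite index containing $P_\ell$.
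Let $f\in K(X)$ be a nonzero rational function whose coefficients, zeros and poles
lie in $A\cup\{\infty\}$. Suppose that some zero or pole has order prime to $\ell$.
Then $f(t)\notin U$ for all $t$ generic over $A$.
\end{Corollary}
\begin{proof}
Let $y$ be generic over $At$. Then $x=(ty,y)$ is generic in $K^2$ over $A$. We can
write $f(t)=c\prod_i(L_ix)^{n_i}$, with one linear form $L_i$ for each zero or pole,
and with $n_1$ prime to $\ell$. Suppose that $f(t)\in U$. Apply Proposition
\ref{forms} with $V=K^*/U$ and $F_i=n_i\chi_U$ (redefined to be $0$ at $0$). We get
$\chi_U(L_1x)\in\acl(A)$, contrary to Fact \ref{generics}(ii).
\end{proof}

When $\mu_\ell\subseteq K$, put $N_a=\{b:(a,b)=0\}$. This is the group of norms from
$K(a^{1/\ell})$. The groups $N_a$ are uniformly definable and contain $P_\ell$, and
$b\in N_a$ if and only if $a\in N_b$.

\begin{Proposition}\label{roots}
If $K$ contains all roots of unity of $\ell$-power order, then every $N_a$ has
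finite index in $K^*$.
\end{Proposition}
\begin{proof}
Name these roots of unity. Let $R$ be the set of $a$ such that $N_a$ has finite
index. It is a group, since $N_{a/b}\supseteq N_a\cap N_b$. So it is enough to show
that $R$ contains every generic $t$.

Put $w_k=t^{\ell^k}$. Each $\zeta\in\mu_{\ell^k}$ is an $\ell$th power, so
\begin{equation}\label{steinberg}
(t,1-w_k)=\sum_{\zeta\in\mu_{\ell^k}}(t,1-\zeta t)
=\sum_{\zeta\in\mu_{\ell^k}}(\zeta t,1-\zeta t)=0.
\end{equation}

\noindent
{\em Claim.} $N_{1-w_k}$ has finite index for some $k$.

\noindent
Let $h$ be generic in $P_\ell$ over $t$, and put $u=th$. By (\ref{steinberg}),
$(u,1-w_k)=0$ for all $k$. As $t$ is generic over $h$, so is $u$. Hence $h$ is generic
in $P_\ell$ over $u$, and $h^{-\ell^k}$ is generic in $P_{\ell^{k+1}}$ over $u$. Since
$w_k=u^{\ell^k}h^{-\ell^k}$, the ranks for $K^*$ satisfy
\[ D(w_k/u)=D(P_{\ell^{k+1}}). \]
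Let $(u^*,w)$ realize the limit of the types $\tp(u,w_k)$ along a nonprincipal
ultrafilter. Then $u^*$ is generic, $w\neq1$, $(u^*,1-w)=0$, and $w\in P_{\ell^k}$ for
all $k$. By Fact \ref{ranks}(iv),
\[ D(w/u^*)\geq\min_kD(P_{\ell^k})\geq D(w/\emptyset). \]
So $w$ and $u^*$ are independent. Thus $N_{1-w}$ contains an element which is generic
over $w$, and has finite index $n$, say. Having index $n$ is a first-order condition
on $w$, so it holds for some $w_k$. This proves the claim.

\medskip
Fix such a $k$, and let $N=N_{1-w_k}$. Let $v$ be any generic of $N$ over $t$. Then $t$
is generic over $v$, and $1-t^{\ell^k}\in N_v$. The polynomial $1-X^{\ell^k}$ has
simple roots, all in $K$. So Corollary \ref{split} shows that $v\in R$. Every element
of $N$ is a quotient of two such generics, whence $N\subseteq R$. Finally $t\in N$ by
(\ref{steinberg}).
\end{proof}

For $\ell=2$ we can do without roots of unity. The role of Frobenius in
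Proposition \ref{charp} is taken over by the doubling map of a conic, which is a
R\'edei function.

\begin{Proposition}\label{two}
If $\ell=2$, then every $N_a$ has finite index in $K^*$.
\end{Proposition}
\begin{proof}
Suppose that $U=N_a$ has infinite index, and name $a$. Then $a$ is not a square, $U$
is the set of nonzero values of $x^2-ay^2$, and $P_2$ has infinite index as well.

Let $E$ be the quadratic algebra $K[\iota]$ with $\iota^2=-a$, and let $C=E^*/K^*$. The
map $\tau(x+y\iota)=y/x$ is an injection of $C$ into $K\cup\{\infty\}$. It sends $1$ to
$0$ and $\iota$ to $\infty$. From $(x+y\iota)^2=(x^2-ay^2)+2xy\iota$ we see that the
kernel of squaring on $C$ is $\{1,\iota\}$, that $\iota$ is not a square in $C$, and that
\[ \tau(z^2)=\frac{2\tau(z)}{1-a\tau(z)^2}\qquad(z\neq1,\iota). \]
The denominator lies in $U$. Put $\rho(z)=\chi_U(\tau(z))$ for $z\neq1,\iota$, and
$\rho(1)=\rho(\iota)=\infty$. As $4\in U$, we obtain
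\begin{equation}\label{redei}
\rho(z^4)=\rho(z)\qquad\mbox{for all }z\in C.
\end{equation}

\noindent
{\em Claim 1.} There are $\beta_1,\dots,\beta_N\in C$ such that the tuple
$(\rho(z\beta_i))_{i\leq N}$ determines $z^2$.

\noindent
For $z=x+y\iota$, the function
\[ b\mapsto\tau(z(1+b\iota))=\frac{y+xb}{x-ayb} \]
is fractional linear, with zero $-\tau(z)$ and pole $-\tau(z\iota)$. If $z^2\neq z'^2$,
then $z,z\iota,z',z'\iota$ are distinct. So the quotient of the functions attached to
$z$ and $z'$ has two simple zeros and two simple poles, all in $K\cup\{\infty\}$. By
Corollary \ref{split}, $\rho(z(1+b\iota))\neq\rho(z'(1+b\iota))$ for $b$ generic over
$z,z'$. Lemma \ref{kim} now gives the claim, with $\beta_i=1+b_i\iota$.

\medskip\noindent
{\em Claim 2.} $C^{[2]}$ has finite index in $C$.

\noindent
Define $g_j(w)$ to be $z^2$, where $z\in C$ satisfies
$\rho(z\beta_i)=\rho(w\beta_i^{4^j})$ for all $i\leq N$. By Claim 1 the $g_j$ are
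uniformly definable partial functions. By (\ref{redei}), $g_j(z^{4^j})=z^2$. Let
$G_j=C^{[4^j]}$ and $f_j(w)=g_j(w)C^{[8]}$. Then $f_j$ is constant on the cosets of
$G_{j+1}$ in $G_j$, and maps $G_j$ onto $C^{[2]}/C^{[8]}$. By Lemma \ref{chain} this
group is finite. Squaring has finite kernel, so $C/C^{[2]}$ is finite too.

\medskip
The homomorphism $E^*\to K^*/P_2$ induced by the norm $x^2+ay^2$ kills $K^*$ and all
squares. By Claim 2 its kernel has finite index, and so contains a generic of $E^*$.
Now $E$ is a field or is isomorphic to $K\times K$, and in either case the generics of
$E^*$ are those of the additive group. So there are independent generics $x,y$ of $K$
with $v=x^2+ay^2\in P_2$. Let $y'$ realize $\tp(y/x)$ independently from $y$ over $x$.
Then $x,y,y'$ are independent generics, and $v'=x^2+ay'^2\in P_2$.

Consider the ranks for the affine group acting on $K$. As $x^2$ is generic in $P_2$ over
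$y,y'$, we have
\[ D(v/y,y')=D(x^2/y,y')=D(P_2)\geq D(v/\emptyset). \]
So $v$ is independent from $y,y'$. Therefore the generic element
$v-v'=a(y-y')(y+y')$ is generic over $v$, and it follows that $v'$ is generic. But
$v'\in P_2$, which has infinite index. This is a contradiction.
\end{proof}

\begin{Theorem}\label{zero}
Let $K$ be a field of characteristic $0$ definable in a simple theory $T$, and let
$\ell$ be a prime. Suppose that $\ell=2$, or that $K(\mu_\ell)$ contains all roots of
unity of $\ell$-power order. Then $\Br(K)[\ell]$ is finite. If $T$ is stable, it is
trivial.
\end{Theorem}
\begin{proof}
The degree of $K(\mu_\ell)$ over $K$ is prime to $\ell$, so restriction is injective on
$\Br(K)[\ell]$, and we may assume that $\mu_\ell\subseteq K$. By the Merkurjev--Suslin
theorem \cite{MS}, $\Br(K)[\ell]$ is then generated by the symbols $(a,b)$. By
Propositions \ref{roots} and \ref{two}, each $N_a$ has finite index. If $T$ is stable,
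then $K^*$ is connected \cite[Theorem 5.10]{Poizat}. So $N_a=K^*$ for all $a$, and all
symbols vanish.

In general we use an argument going back to Neumann \cite{Neumann}. By compactness
the orders of the groups $(a,K^*)\cong K^*/N_a$ are bounded. Choose $c$ such that
$W=(c,K^*)$ has the largest order, and list $W$ as $(c,v_1),\dots,(c,v_n)$. The group
$B=\bigcap_iN_{v_i}$ has finite index. For $d\in B$ the group $(cd,K^*)$ contains $W$,
so it equals $W$, and hence $(d,K^*)\subseteq W$. Let $d_1,\dots,d_r$ represent the
cosets of $B$. Then every symbol lies in the finite group $W+\sum_j(d_j,K^*)$.
\end{proof}

\begin{Corollary}
Every smooth conic over a stable field has a rational point. A stable field which
contains all roots of unity has trivial Brauer group.
\end{Corollary}
\begin{proof}
Smooth conics without a rational point give nonzero elements of $\Br(K)[2]$.
So both statements follow from Theorems \ref{main} and \ref{zero}, together with
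Wedderburn's theorem in the case of finite fields.
\end{proof}

Two gaps remain. First, for odd $\ell$ and without the roots of unity, the
polynomial $1-X^{\ell^k}$ need not split over $K$, and we do not know Corollary
\ref{split} for such polynomials. Second, in an unstable theory the norm groups may
have finite index without the $\ell$th powers being known to. We then cannot apply
Fact \ref{generics}(iii) to pass from finiteness to triviality.

\section{Simple division rings}
Here we combine section 4 with the following theorem of Milliet \cite{Milliet}.

\begin{Fact}\label{milliet}
A division ring of positive characteristic with simple theory is
finite-dimensional over its centre.
\end{Fact}

\begin{Theorem}\label{division}
Every division ring of positive characteristic definable in a simple theory is
commutative.
\end{Theorem}
\begin{proof}
Let $\Delta$ be such a division ring, and let $K$ be its centre, which is definable. By
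Fact \ref{milliet}, $\Delta$ is a finite-dimensional central division algebra over
$K$. If $K$ is finite, then so is $\Delta$, and Wedderburn's theorem applies. If $K$ is
infinite, then $\Br(K)=0$ by Theorem \ref{main}, and so $\Delta=K$.
\end{proof}

In characteristic $0$ we have no analogue of Fact \ref{milliet}, and our results apply
only to division rings which are finite-dimensional over their centres. Such a ring is
commutative if the theory has finite weight. If the theory is stable, then the ring has
odd dimension, and is commutative provided that its centre contains all roots of unity.

\end{document}
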